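\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\cL{\mathcal{L}}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{\Large Asymptotically spherical hole filling for non-radial
solutions of the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the closing of a hole in the support of a solution of
$$u_t=\Delta u^m,\qquad m>1,$$
in $\R^n$, $n\ge2$. Radial holes are known to close like the self-similar
solution of Aronson and Graveleau. We prove that the same is true of every
bounded solution which is invariant under an irreducible group of
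orthogonal maps, when $m$ exceeds an explicit threshold. The threshold is
at most $3$ in every dimension. For $k$-fold symmetry in the plane it is
$2$ if $k=3$ and $1+8/k^2$ if $k\ge4$. The initial data need not be close
to a radial function, and no regularity, monotonicity or non-degeneracy is
assumed. The hole becomes smooth and strictly convex before it disappears,
and it approaches a ball at a power rate. In these ranges of $m$, this
proves the behavior found numerically by Betel\'u, Aronson and Angenent.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $m>1$. Given a nonnegative function
$u_0\in L^\infty(\R^n)$, $u_0\not\equiv0$, which vanishes near the origin,
let $u$ be the bounded weak solution of
$$
\left\{\begin{array}{ll}
u_t=\Delta u^m &\hbox{in }\R^n\times(0,\infty),\\[2pt]
u(x,0)=u_0(x).
\end{array}\right.\leqno(P)
$$
The {\it pressure} $v=\frac{m}{m-1}u^{m-1}$ is continuous for $t>0$. Where
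it is positive, it is a smooth solution of
\begin{equation}\label{pressure}
v_t=(m-1)v\Delta v+|\nabla v|^2 .
\end{equation}
The positive set of $v$ expands with finite speed and eventually reaches
every point (see \cite{V}). Hence the inner radius of the hole,
$$r^{in}(t)={\rm dist}\big(0,\{v(\cdot,t)>0\}\big),$$
first vanishes at some time $T\in(0,\infty)$, the {\it focusing time}. The
{\it focusing problem} asks for the behavior of $v$ near $(0,T)$. In the
plane, $m=2$ models groundwater flow, and $m=4$ models a viscous layer
which covers a dry spot under gravity.

\subsection{Background}

Aronson and Graveleau \cite{AG} found an exponent
$\alpha=\alpha(n,m)\in(0,1)$ and a family of radial self-similar solutions
$g_c$, $c>0$, of (\ref{pressure}) with $g_c(x,0)=c|x|^\alpha$. For $t<0$
the hole of $g_c$ is a ball of radius $\xi_*(c|t|)^{1/\mu}$, where
$$\mu=2-\alpha$$
and $\xi_*=\xi_*(n,m)$. (See Lemma~\ref{grav}.) These solutions show that
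the pressure need not be Lipschitz continuous when $n\ge2$. Angenent and
Aronson \cite{AA1} proved that a radial focusing solution converges, after
rescaling, to one of the $g_c$.

Non-radial holes can behave differently. Angenent and Aronson \cite{AA2}
analyzed the linearization at $g_c$ and showed that non-radial self-similar
solutions bifurcate from it as $m$ decreases to $1$. The formal and
numerical study \cite{AABL} indicates that elongated holes become more and
more eccentric. Betel\'u, Aronson and Angenent \cite{BAA} computed planar
solutions with $k$-fold rotational symmetry, $k\ge3$. They found that the
hole becomes a rounded polygon for $m<m_k$ and a circle for $m>m_k$, where
$$m_3\in(1.69,1.70),\quad m_4\in(1.32,1.321),\quad
m_5\in(1.18,1.19),\quad m_6\in(1.12,1.13).$$
See also \cite{M}. As far as we know, convergence to $g_c$ has been proved
only for radial solutions. Here we prove it for all solutions with a
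suitable discrete symmetry, in explicit ranges of $m$.

\subsection{Main difficulties}

The exponent $\alpha$ is not given by a conservation law, and ordered
solutions generally focus at different times. So the comparison principle
does not tell us at which scale to look at the solution. Also, the equation
degenerates on a free boundary for which we have no a priori smoothness.

We first show that symmetry forces a small oscillation on spheres. Angular
periodicity is used for this purpose in \cite{AC}, for a flame problem with
small period. To reach every $k\ge3$ and every dimension, we work with the
potential $w=\int u^m\,dt$. The difference between $w$ and a rotated copy
of $w$ solves $\phi_t=D\Delta\phi$ with $D\ge0$, and $D$ is almost
increasing in time. After an integration in time, $\phi$ obeys the
differential inequality which Carleman \cite{C} used for harmonic
functions. The resulting decay is not affected by the degeneracy.

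The second difficulty is that uniform closeness to a radial solution does
not control the constant $c$, since a thin layer of fluid running ahead of
the main front can change it. We therefore compare slopes. On the positive
set of $g_c$ we have $\partial_rg_c=F_c(r,g_c)$ for a function $F_c$, and
we show that the inequalities $v_r\ge F_c(r,v)$ and $v_r\le F_c(r,v)$ are
almost preserved. This is a differential form of the intersection
comparison which is classical for radial solutions (see \cite{AA1},
\cite{V}). Our barriers are needed only away from the free boundary, and
the total loss in $c$ over all scales is small.

\subsection{Open problems}

Our thresholds are not expected to be sharp. For $k=3,4,5,6$ they equal
$2$, $1.5$, $1.32$ and $11/9$. We prove nothing between $m_k$ and these
values. In particular the endpoint $k=3$, $m=2$ is not covered. Convergence
to the polygonal solutions for $m<m_k$, and the behavior of holes with no
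symmetry, are not treated here.

\subsection{Main results}

Let $G$ be a closed subgroup of $O(n)$. We use either of the following
assumptions.
\begin{itemize}
\item[(a)] For some integer $\ell\ge3$, there is no nonzero $G$-invariant
spherical harmonic of degree $1,\dots,\ell-1$, and
$$m>1+\frac{2(n+3)}{(\ell-2)(\ell+n)}.$$
\item[(b)] $n=2$, $G$ contains the rotation by $2\pi/k$, and either $k=3$
and $m>2$, or $k\ge4$ and $m>1+8/k^2$.
\end{itemize}

\begin{theorem}\label{main}
Let $u$ solve $(P)$ with $G$-invariant initial data, and assume (a) or (b).
Then there are constants $c\in(0,\infty)$ and $r_1>0$ with the following
properties.
\begin{itemize}
\item[(i)] The solution is asymptotically self-similar: as $\lambda\to0$,
$$\lambda^{-\alpha}v(\lambda x,T+\lambda^\mu t)\to g_c(x,t)
\quad\hbox{locally uniformly in }\R^n\times\R .$$
In particular $v(x,T)=(c+o(1))|x|^\alpha$ as $x\to0$.
\item[(ii)] For $t<T$ close to $T$, the hole
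$\{v(\cdot,t)=0\}\cap B_{r_1}$ is a smooth strictly convex body. Divided by
$\xi_*(c(T-t))^{1/\mu}$, it converges to the unit ball in $C^\infty$.
\item[(iii)] Let $r^{out}(t)$ be the maximum of $|x|$ on this hole. There
are $C,\gamma>0$ such that, for $t<T$ close to $T$,
$$r^{out}(t)\le\big(1+C(T-t)^\gamma\big)\,r^{in}(t).$$
\end{itemize}
\end{theorem}

For larger $m$ this determines exactly which symmetries force spherical
focusing.

\begin{corollary}\label{cor}
Let $m>3$, or let $n=2$ and $m>2$. The conclusions of Theorem~\ref{main}
hold for all $G$-invariant data if and only if $G$ acts irreducibly on
$\R^n$.
\end{corollary}

\noindent{\bf Remark 1.} Apart from its symmetry, the initial zero set is
an arbitrary neighborhood of the origin. It may be unbounded, and the hole
may break into many pieces before time $T$.

\medskip
\noindent{\bf Remark 2.} If $G$ is irreducible and contains $-I$, then (a)
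holds with $\ell=4$ for all $m>2-\frac1{n+4}$. In $\R^3$, the rotation
groups of the tetrahedron, the cube and the icosahedron give the ranges
$m>3$, $m>13/7$ and $m>4/3$. For $G=O(n)$ every $\ell$ is allowed, and we
recover radial convergence for all $m>1$.

\subsection{Outline of the paper}

Section~\ref{sec2} collects known results and describes the function $F_c$.
Section~\ref{sec3} bounds the oscillation of $v$ on spheres. This is the
only step in the proof of Theorem~\ref{main} which uses symmetry.
Section~\ref{sec4} gives a rough lower bound on $r^{in}$, needed only under
assumption (b). The barriers for $v_r$ are built in Section~\ref{sec5}. In
Section~\ref{sec6} they show that the hole and the pressure obey the
Graveleau scaling. In Section~\ref{sec7} we identify the blow-up limit and
deduce the statements on the free boundary.

\section{Preliminary lemmas and notations}\label{sec2}

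The following conventions hold in the rest of the paper.

\medskip
\noindent$\bullet$ Time is translated so that focusing occurs at $t=0$. The
solution then starts at $t=-T$.

\noindent$\bullet$ $\kappa=m-1$ and $r=|x|$. The subscript $r$ denotes the
radial derivative. The operators $\nabla_S$ and $\Delta_S$ act on the unit
sphere.

\noindent$\bullet$ $B_\rho(y)$ is the open ball with radius $\rho$ and
center $y$, and $B_\rho=B_\rho(0)$.

\noindent$\bullet$ $C$ is a positive constant which may depend on $n$, $m$,
$G$ and $u_0$. We write $A\approx A'$ if $A/C\le A'\le CA$.

\noindent$\bullet$ We often use that $\tau\rho^{-2}v(\rho x,\tau t)$ solves
(\ref{pressure}) for all $\rho,\tau>0$.

\begin{lemma}[\cite{AB}, \cite{V}]\label{ab}
There is $K>0$ such that for $-T/2\le t\le0$
\begin{equation}\label{AB}
\Delta v\ge-K,\qquad v_t\ge|\nabla v|^2-Kv
\end{equation}
in the sense of distributions. In particular $e^{Kt}v$ is nondecreasing in
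$t$.
\end{lemma}

The function $\tilde v=e^{Kt}v$ satisfies
$\tilde v_t\ge|\nabla\tilde v|^2$ for $t\le0$. Integrate this along the
segment from $(x,t)$ to $(0,0)$, first for the smooth solutions with data
$u_0+\delta$. Since $v(0,0)=0$, we get $v\le e^{K|t|}r^2/(4|t|)$. Thus for
$t_0<0$ close to $0$,
\begin{equation}\label{quad}
v(x,t)\le e^{K|t_0|}\frac{r^2}{4|t|}\le\frac{r^2}{|t|}
\qquad\hbox{for }t_0\le t<0 .
\end{equation}
The time $t_0\in(-1,0)$ is fixed in Section~\ref{sec3}. We put
$r_0=\min\{1,r^{in}(t_0)\}$.

\begin{lemma}[\cite{DF}, \cite{V}]\label{holder}
If a solution satisfies $0\le v\le M$ in $B_2\times[-1,0]$, then it is
H\"older continuous in $B_{3/2}\times[-1/2,0]$, with exponent and norm
depending only on $n$, $m$ and $M$.
\end{lemma}

\begin{lemma}\label{speed}
Let $\delta_0=1/(4n\kappa+8)$. If $v(\cdot,s)=0$ in $B_\rho(y)$ and
$v\le\delta_0\rho^2/(t-s)$ in $B_\rho(y)\times[s,t]$, then $v(y,t)=0$.
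\end{lemma}

\begin{proof}
Compare $v(x,\tau)$ with the solution $2\delta_0|x-y|^2/(2t-s-\tau)$.
\end{proof}

It follows that $r^{in}$ is continuous and nonincreasing, with
$r^{in}(0)=0$.

\begin{lemma}[\cite{AG}, \cite{AA1}, \cite{AA2}]\label{grav}
There are $\alpha\in(0,1)$, $\xi_*>0$ and a continuous radial solution
$g\ge0$ of (\ref{pressure}) in $\R^n\times\R$ such that, with
$\mu=2-\alpha$,
$$g(\lambda x,\lambda^\mu t)=\lambda^\alpha g(x,t),\qquad
g(x,0)=r^\alpha,\qquad
\{g=0\}=\{t\le0,\ r\le\xi_*|t|^{1/\mu}\}.$$
For $t<0$, $g$ is smooth up to its free boundary, and $g_r>0$ there.
\end{lemma}

For $t>0$, $g$ is the unique nonnegative continuous solution with initial
value $r^\alpha$ (see \cite{BCP}, \cite{DK}). We set
$g_c(x,t)=c\,g(x,ct)$.

\begin{lemma}[{\cite[Theorem 1]{KKV}}]\label{kkv}
There is $\bar\delta>0$ with the following property. If $\delta\le\bar\delta$
and a solution satisfies
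$$(x_n+t-\delta)_+\le v\le(x_n+t+\delta)_+
\quad\hbox{in }B_1\times(-1,0],$$
then in $B_{1/2}\times(-1/2,0]$ its free boundary is smooth and
$|\partial_t^i\nabla^j(\nabla v-e_n)|\le C_{ij}\delta$ on $\{v>0\}$, for
all $i,j\ge0$.
\end{lemma}

Next we express the slope of $g$ through its value.

\begin{lemma}\label{lemf}
We have $g_t>0$ on $\{g>0\}$. There is a smooth function
$f:[0,\infty)\to(0,\infty)$ such that $g_r=r^{\alpha-1}f(g/r^\alpha)$ on
$\{g>0,\ r>0\}$. It satisfies $f(1)=\alpha$ and
\begin{equation}\label{f}
f\approx(1+z)^{1-2/\alpha},\qquad
(1+z)|f'|+(1+z)^2|f''|\le Cf,\qquad f-zf'\approx f .
\end{equation}
\end{lemma}

\begin{proof}
1. The estimate of \cite{AB} gives $\Delta g\ge-C/(t-s)$ for every $s<t$,
so $\Delta g\ge0$. Hence $r^{n-1}g_r$ is nondecreasing and $g_t\ge g_r^2$.
For $t\le0$ we have $g(0,t)=0$, so $g_r>0$ wherever $g>0$. For $t>0$,
self-similarity gives $g_t(0,t)>0$. So $\Delta g(0,t)>0$, and $g_r>0$ for
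$r>0$. Thus $g_t>0$ on $\{g>0\}$, and also up to the free boundary for
$t<0$. Therefore $f$ is defined by
$$f(g(1,t))=g_r(1,t),\qquad t\ge-\xi_*^{-\mu},$$
and it is smooth and positive on $[0,\infty)$. At $t=0$ we get
$f(1)=\alpha$.

Write $g(r,1)=h(r^2)$, where $h$ is smooth and $h(0),h'(0)>0$. For $t>0$
and $y=t^{-2/\mu}$, the number $z=g(1,t)$ satisfies
$$z^{-2/\alpha}=y\,h(y)^{-2/\alpha},\qquad f(z)/z=2yh'(y)/h(y).$$
Hence $f(z)=z^{1-2/\alpha}\tilde h(z^{-2/\alpha})$ for large $z$, with
$\tilde h$ smooth and $\tilde h(0)>0$. This proves (\ref{f}) for large $z$.
Near $z=0$, (\ref{f}) is clear. It remains to show that $(f/z)'<0$ for
$z>0$.

\medskip
2. Let $\sigma=rg_r/g$. We must show $\sigma_t<0$. With a dot for
$r\partial_r$, self-similarity gives
$$\sigma=\alpha-\mu tg_t/g,\qquad \mu t\sigma_t=-\dot\sigma .$$
The first identity shows that $\sigma_t<0$ at $t=0$, that $\sigma>\alpha$
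for $t<0$, and that $\sigma<\alpha$ for $t>0$. Fix $t\ne0$ and put
$Y=r^2/(\mu|t|g)$. Then (\ref{pressure}) becomes the autonomous system
$$\kappa\dot\sigma=|\sigma-\alpha|Y-m\sigma^2-\kappa(n-2)\sigma,\qquad
\dot Y=(2-\sigma)Y .$$
At a zero of $\dot\sigma$ we have $\sigma\neq2$, because the orbit is not
an equilibrium, and
$\kappa\ddot\sigma=|\sigma-\alpha|(2-\sigma)Y$. So critical points of
$\sigma$ are strict minima below the level $2$ and strict maxima above it.

If $t>0$, then $\sigma<2$, and $\dot\sigma>0$ for small $r$. Hence
$\dot\sigma>0$ for all $r>0$.

If $t<0$, then $\sigma$ decreases from $+\infty$ near the free boundary and
tends to $\alpha$ as $r\to\infty$. Also $Y\to\infty$ at both ends. Suppose
$\dot\sigma$ has a zero. Then $\sigma$ has a minimum in $(\alpha,2)$,
followed by a maximum above $2$. So the orbit crosses twice the transversal
half-line $\{\sigma=2,\ \dot\sigma<0\}$. By the Jordan curve theorem, its
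past or its future is bounded, which is false. Hence $\dot\sigma<0$. In
both cases $\sigma_t<0$.
\end{proof}

For $c>0$ define
$$F_c(r,v)=c\,r^{\alpha-1}f\Big(\frac v{c\,r^\alpha}\Big).$$
Then $\partial_rg_c=F_c(r,g_c)$ on $\{g_c>0\}$. By (\ref{f}), $F=F_c$
satisfies
\begin{equation}\label{F}
r|F_r|+v|F_v|+rv|F_{rv}|\le CF,\qquad
|F_v|+v|F_{vv}|\le \frac Cr,\qquad c\,\partial_cF\approx F .
\end{equation}

\section{Oscillation of $v$ on spheres}\label{sec3}

In $B_{r_0}\times[t_0,0]$ define
$$w(x,t)=\int_{t_0}^tu^m(x,s)\,ds .$$
Since $u(\cdot,t_0)=0$ in $B_{r_0}$, we have $\Delta w=u$. As $u$ is
H\"older continuous, $w_t$ and $\nabla^2w$ are continuous. For $O\in O(n)$
let
$$\phi(x,t)=w(x,t)-w(Ox,t),\qquad
D(x,t)=m\int_0^1\big(su(x,t)+(1-s)u(Ox,t)\big)^\kappa ds .$$
Then $\phi(\cdot,t_0)=0$, and $e^{Kt}D$ is nondecreasing in $t$. By
(\ref{quad}),
\begin{equation}\label{phi}
\phi_t=D\Delta\phi,\qquad 0\le D\le\bar\kappa\frac{r^2}{|t|},\qquad
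\bar\kappa:=\frac\kappa4e^{K|t_0|}.
\end{equation}

\begin{lemma}\label{carleman}
Let $\ell$ be as in (a) and let $j\ge0$. Define $L\ge\ell$ by
$$L(L+n-2)=\ell(\ell+n-2)+\frac j{2\bar\kappa}.$$
Then, for $r\le r_0/2$ and uniformly in $O$,
$$I(r):=\Big(\int_{t_0}^0\int_{S^{n-1}}\phi(ry,t)^2\,e^{-Kt}|t|^j\,dy\,dt
\Big)^{1/2}\le Cr^L .$$
\end{lemma}

\begin{proof}
We claim that for each $x\neq0$
\begin{equation}\label{timeint}
\int_{t_0}^0\phi\,\Delta\phi\;e^{-Kt}|t|^jdt\ \ge\
\frac j{2\bar\kappa r^2}\int_{t_0}^0\phi^2e^{-Kt}|t|^jdt .
\end{equation}
Let $t_x$ be the last time in $[t_0,0]$ at which $D(x,\cdot)$ vanishes. For
$t\le t_x$ we have $\phi(x,t)=0$. For $t>t_x$ the function
$E=e^{-Kt}/D$ is positive, continuous and nonincreasing, and
$$\phi\,\Delta\phi\;e^{-Kt}|t|^j
=\frac12\big(\phi^2|t|^j\big)_tE+\frac j2\phi^2|t|^{j-1}E .$$
An integration by parts in the Stieltjes sense gives, for $t_x<s<0$,
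$$\int_s^0\big(\phi^2|t|^j\big)_tE\,dt\ge-\phi(x,s)^2|s|^jE(s).$$
Since $|\phi_t|\le CD$ and $e^{Kt}D$ is nondecreasing,
$|\phi(x,s)|\le CD(x,s)$. So the right side tends to $0$ as $s\to t_x$. Now
(\ref{timeint}) follows from the upper bound on $D$ in (\ref{phi}).

On each sphere, the components of $w$ of degree $1,\dots,\ell-1$ are
$G$-invariant, hence zero. So $\phi$ has no component of degree less than
$\ell$, and $\int|\nabla_S\phi|^2\ge\ell(\ell+n-2)\int\phi^2$. Where $I>0$,
the Cauchy--Schwarz inequality and (\ref{timeint}) give
$$I\Big(I''+\frac{n-1}rI'\Big)\ge
\iint\Big(\phi\Delta\phi+\frac{|\nabla_S\phi|^2}{r^2}\Big)e^{-Kt}|t|^j
\ge\frac{L(L+n-2)}{r^2}I^2 .$$
The function $r^L$ satisfies this with equality. So $I-Cr^L$ has no
positive interior maximum. It vanishes at $r=0$, and it is negative at
$r=r_0/2$ if $C$ is large.
\end{proof}

In the plane a reflection gives a pointwise bound.

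\begin{lemma}\label{wedge}
Let $n=2$ and let $k$ be as in (b). Let $L\ge k$ and
$b=\bar\kappa(L^2-k^2)$. Then $|\phi|\le Cr^L|t|^{-b}$ in
$B_{r_0/2}\times[t_0,0)$, uniformly in $O$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the polar angle, and first let $O$ be the reflection
$\varphi\mapsto2\varphi_0-\varphi$. As $w$ has period $2\pi/k$, $\phi$
vanishes on both sides of the sector $0\le\varphi-\varphi_0\le\pi/k$. In
this sector
$$\Psi=Cr^L|t|^{-b}\sin k(\varphi-\varphi_0)$$
satisfies
$$\Psi_t-D\Delta\Psi=\Big(\frac b{|t|}-\frac{D(L^2-k^2)}{r^2}\Big)\Psi\ge0 .$$
Since $\nabla w$ is bounded, $|\phi|\le\Psi$ on the arc $r=r_0/2$ if $C$ is
large. The weak maximum principle, which requires only $D\ge0$, gives
$|\phi|\le\Psi$ in the sector.

Now take any two points of a circle $\partial B_r$. After one of them is
rotated by a multiple of $2\pi/k$, their angles are $\varphi_0\pm\varphi_1$
for some $\varphi_0$ and some $\varphi_1\in[0,\pi/k]$. This proves the
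bound for every $O$.
\end{proof}

\begin{proposition}\label{osc}
Assume (a) or (b), and let $d=\max\{1,m/2\}$. There are real numbers $p,q$
with
\begin{equation}\label{pq}
p+\mu q>0,\qquad p+2q\ge0,\qquad \max\{p,\ dp+q\}>0,
\end{equation}
and there is $\gamma_0>0$, such that for $0<r\le r_0/4$ and $t_0/2\le t<0$
\begin{equation}\label{oscv}
\osc_{\partial B_r}v(\cdot,t)\le C\frac{r^2}{|t|}\,\omega(r,t)^{\gamma_0},
\qquad\omega(r,t):=r^p|t|^q .
\end{equation}
\end{proposition}

\begin{proof}
1. Take $L$ from Lemma~\ref{carleman} and $b=(j+1)/2$, or take $L$ and $b$
from Lemma~\ref{wedge}. Put
$$p=L-2-2/\kappa,\qquad q=1/\kappa-b .$$
Fix $(r,t)$ and rescale:
\begin{equation}\label{hat}
\hat v(y,s)=\frac{|t|}{r^2}v(ry,|t|s),\qquad
\hat\phi(y,s)=\frac1{r^2}\Big(\frac{|t|}{r^2}\Big)^{1/\kappa}\phi(ry,|t|s).
\end{equation}
In $Q=B_2\times[-2,-1]$ we have $\hat v\le4$ by (\ref{quad}), and
$\|\hat\phi\|_{L^2(Q)}\le C\omega(r,t)$ by either lemma. Let $\hat u$ be
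the density with pressure $\hat v$. Then
$\hat\phi_s=\hat u^m(y,s)-\hat u^m(Oy,s)$, and by Lemma~\ref{holder} this
function is uniformly H\"older continuous in $B_{3/2}\times[-3/2,-1]$.

Suppose $|\hat\phi_s(y,-1)|=\delta>0$ with $|y|=1$. Then
$|\hat\phi_s|\ge\delta/2$ in $B_\varrho(y)\times[-1-\varrho,-1]$, where
$\varrho$ is comparable to a fixed power of $\delta$. Hence
$\delta^2\varrho^{n+3}\le C\omega^2$. Since $\hat v$ is a H\"older
continuous function of $\hat u^m$ and $O$ is arbitrary, (\ref{oscv})
follows.

\medskip
2. Assume (a). If $\kappa>2$, take $j=0$. Then $L=\ell$, $p>0>q$ and
$p+2q=\ell-3\ge0$, which gives (\ref{pq}). If $\kappa\le2$, take
$j=2/\kappa-1$. Then $q=0$, and we need $L>2+2/\kappa$. This holds for
$t_0$ close to $0$ provided
$$\ell(\ell+n-2)+\frac4{\kappa^2}-\frac2\kappa>
\Big(2+\frac2\kappa\Big)\Big(n+\frac2\kappa\Big).$$
The last inequality is $\kappa(\ell-2)(\ell+n)>2(n+3)$, which is (a).

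\medskip
3. Assume (b). Since $\mu>1\ge1/d$, it suffices to have $q>0$ and $dp+q>0$.

If $\kappa k\le2$, then $k\ge4$ and $d=1$. Take $L=2/\kappa$. Then $p=-2$,
and $q\to\kappa k^2/4>2$ as $t_0\to0$.

If $\kappa k>2$, take $L=k$, so that $b=0$ and $q=1/\kappa$. For
$\kappa\le1$ we have $k\ge4$ and $dp+q=k-2-1/\kappa>k/2-2\ge0$. For
$\kappa>1$ we have $p\ge1-2/\kappa$, so $dp+q\ge(\kappa-1)/2>0$.
\end{proof}

From now on $t_0$, $p$, $q$ and $\omega$ are fixed. Along each ray, where
$v>0$, we write (\ref{pressure}) as
\begin{equation}\label{ray}
v_t=\kappa v\Big(v_{rr}+\frac{n-1}rv_r\Big)+v_r^2+e,\qquad
e:=\frac{\kappa v\Delta_Sv+|\nabla_Sv|^2}{r^2}.
\end{equation}
The error $e$ is small wherever $v$ is not too small.

\begin{lemma}\label{angular}
There is $N\ge2$ such that the following holds for all small $\delta>0$. If
$$|t|v(x,t)/r^2\ge\delta\quad\hbox{and}\quad r+|t|+\omega(r,t)\le\delta^N,$$
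then at $(x,t)$
$$|e|+r|e_r|\le\delta\frac{r^2}{t^2},\qquad
-\delta\frac r{|t|}\le v_r\le\frac{2^n}r\sup_{B_{2r}}v(\cdot,t)
+\delta\frac r{|t|}.$$
\end{lemma}

\begin{proof}
Rescale as in (\ref{hat}). In this proof the exponents $C$ do not depend on
$N$. If $N$ is large, (\ref{oscv}) gives $\hat v(\cdot,-1)\ge\delta/2$ on
$\partial B_1$. By Lemma~\ref{holder}, $\delta/4\le\hat v\le4$ within
distance $\delta^C$ of $\partial B_1\times\{-1\}$, for $s\le-1$. Interior
estimates for non-degenerate parabolic equations then bound the $C^4$ norm
of $\hat v(\cdot,-1)$ by $\delta^{-C}$, in a shell of width $\delta^C$
around $\partial B_1$.

Let $\bar v$ be the spherical mean of $\hat v(\cdot,-1)$. In the shell,
$|\hat v-\bar v|\le C\delta^{N\gamma_0}$ by (\ref{oscv}). By interpolation,
$$\|\hat v(\cdot,-1)-\bar v\|_{C^3}\le\delta^{N\gamma_0/4-C}.$$
For large $N$ this gives the bound on $e$ and $e_r$. It also gives
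$|\hat v_r-\bar v_r|\le\delta/2$ on $\partial B_1$.

By (\ref{AB}), $h(y)=\bar v(y)+K|t||y|^2$ is radial, nonnegative and
subharmonic. So $|y|^{n-1}h_r$ is nonnegative and nondecreasing, and
$0\le h_r(1)\le2^{n-1}h(2)$. Since $|t|\le\delta^2$, the bounds on $v_r$
follow.
\end{proof}

\section{Rough lower bound on the inner radius}\label{sec4}

When $p\le0$, we need to know that the hole is large enough for
(\ref{oscv}) to be useful near its boundary.

\begin{lemma}\label{rough}
For every $d'>d=\max\{1,m/2\}$, we have $r^{in}(t)\ge|t|^{d'}$ for $t<0$
close to $0$.
\end{lemma}

\begin{proof}
We work in $\{u>0\}\cap(B_{r_0}\times[t_0,0])$. Let $U=u^m$, $y=\log U$ and
$\cL=\partial_t-\kappa v\Delta$. Then
$$\cL U=0,\qquad \cL y=\kappa v|\nabla y|^2,\qquad
\cL U_t=\frac\kappa m\frac{U_t^2}U .$$
Put $K_1=1+Km/\kappa$ and $\zeta=U_t+K_1U$. By (\ref{AB}) and the last
identity,
\begin{equation}\label{zeta}
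\frac\zeta U\ge1+\frac{\kappa v|\nabla y|^2}m,\qquad
\frac{\cL\zeta}\zeta\ge\frac\kappa m\frac\zeta U-2K_1 .
\end{equation}

Fix $s$ with $\max\{1,\kappa\}/m<s<1$. Then $s>1/2$, and
$s(1-s)+2\delta\le\kappa/m^2$ for some $\delta>0$. For $R>0$ choose a
smooth concave function $h$ such that $h(y)=sy$ for $y\ge-R$, $h'=2$ near
$-\infty$, and $h''\ge-\delta$. Note that $h(y)\le sy$. Let
$$\Psi=e^{-(2K_1+1)t}\,\eta^{2m/\kappa}e^{h(y)},\qquad\eta=r_0^2-r^2 .$$
We have $e^{-h}\cL e^h=(h'-h'^2-h'')\kappa v|\nabla y|^2$. Estimating the
cross term by Young's inequality and using (\ref{zeta}), we get
\begin{align*}
\frac{\cL\Psi}\Psi&\le\big(s(1-s)+2\delta\big)\kappa v|\nabla y|^2
+\frac{Cv}{\eta^2}-2K_1-1\\
&\le\frac{\cL\zeta}\zeta+\frac{Cv}{\eta^2}-1,
\end{align*}
where $C$ does not depend on $R$.

Since $\zeta\ge U$, the quotient $\Psi/\zeta$ tends to $0$ as $U\to0$ or
$\eta\to0$. Also $U=0$ at time $t_0$. So $\Psi/\zeta$ attains its maximum
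at a point with $U>0$, $\eta>0$ and $t>t_0$. There
$\cL\Psi/\Psi\ge\cL\zeta/\zeta$. Hence $\eta^2\le Cv$, that is,
$\eta^{2m/\kappa}\le CU$, and so $\Psi/\zeta\le CU^s\le C$. Letting
$R\to\infty$ gives $\zeta\ge U^s/C$ for $r\le r_0/2$. Near $(0,0)$, where
$U$ is small, it follows that
$$U_t\ge U^s/C\quad\hbox{wherever }U>0 .$$

Choose $x$ with $|x|\le2r^{in}(t)$ and $u(x,t)>0$. Then
$U(x,t/2)^{1-s}\ge|t|/C$. By (\ref{quad}),
$$r^{in}(t)^2\ge C^{-1}|t|^{1+\kappa/(m(1-s))}.$$
The exponent tends to $2d$ as $s$ decreases to $\max\{1,\kappa\}/m$.
\end{proof}

\section{Barriers for the radial slope}\label{sec5}

Let $\psi(r,v,t)$ be smooth for $r,v>0$, and let $Z=v_r-\psi(r,v,t)$.
Differentiating (\ref{ray}) in $r$, we find that on $\{v>0\}$
\begin{equation}\label{Z}
Z_t-\kappa vZ_{rr}=b_1Z_r+b_0Z+\cN[\psi]-\psi_t+e_r-\psi_ve .
\end{equation}
Here $b_0,b_1$ are locally bounded, and $\cN=\cN_1+\cN_2+\cN_3$ with
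\begin{align*}
\cN_1[\psi]&=\kappa v\Big(\psi_{rr}+\frac{n-1}r\psi_r
-\frac{n-1}{r^2}\psi\Big),\\
\cN_2[\psi]&=\psi\Big(2\kappa v\psi_{rv}+(m+1)\psi_r
+\kappa\frac{n-1}r\psi\Big),\\
\cN_3[\psi]&=\psi^2\big(\kappa v\psi_{vv}+m\psi_v\big).
\end{align*}
The points $(r,g_c(r,t))$ cover the quadrant $r,v>0$. So (\ref{Z}), applied
to $g_c$, shows that
\begin{equation}\label{NF}
\cN[F_c]=0 .
\end{equation}

The barriers depend on three parameters $c>0$, $t_1<0$ and $\e_1>0$.
Constants $C$ in this section do not depend on them.

\medskip
\noindent$\bullet$ The self-similar variables are
$$\rho(t)=(c|t|)^{1/\mu},\qquad\xi=\frac r{\rho(t)},\qquad
\chi=\frac{|t|v}{r^2},\qquad V=\chi\xi^2 .$$
As a function of $(r,v,t)$, $V$ does not depend on $r$. On our solution
$\chi\le1$, by (\ref{quad}).

\medskip
\noindent$\bullet$ With $\beta=1/(2m)$, let
$$H_-=\chi^{-\beta}+\xi^\alpha+V,\qquad H_+=H_-+V^{-\beta}.$$

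\noindent$\bullet$ For constants $\nu,B>0$ to be chosen, and $t_1\le t<0$,
let
$$\e(t)=\e_1(t/t_1)^\nu,\qquad c_\pm(t)=c\,e^{\pm B(\e_1-\e(t))},\qquad
\psi^\pm=(1\pm\e H_\pm)\,F_{c_\pm(t)}(r,v).$$

\noindent$\bullet$ Let $f_0=\min_{[0,8]}f$, $\Lambda=2+2^{n+4}/f_0$ and
$\nu_0=\frac14\min\{\beta,\alpha/\mu\}$.

\medskip
We always require $B\e_1\le\log2$, so that $c/2\le c_\pm\le2c$. When the
sign is understood, we write $F=F_{c_\pm(t)}$ and $H=H_\pm$. We also put
\begin{equation}\label{P}
z=\frac v{c_\pm r^\alpha}=\frac c{c_\pm}\chi\xi^\mu,\qquad
S=\frac{|t|F}r=\frac{c_\pm}c\,\xi^{-\mu}f(z).
\end{equation}

\begin{lemma}\label{barrier}
For each $\nu\in(0,\nu_0]$ there is $B>0$ such that, for all small $\e_1$,
$$\pm\big(\psi^\pm_t-\cN[\psi^\pm]\big)\ge\frac{\e F}{|t|}
\qquad\hbox{wherever }0<\chi\le1\hbox{ and }\e H_\pm\le\Lambda .$$
\end{lemma}

\begin{proof}
Let $\theta=1\pm\e H$, so that $|\theta|\le1+\Lambda$. Let
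$J=H-\xi^\alpha-V\ge1$. In the variable $v$, $J$ is homogeneous of degree
$-\beta$. Below, $C$ is independent of $B$.

\medskip
1. By (\ref{F}),
\begin{align*}
|\cN_1[\theta F]-\theta\cN_1[F]|&\le C\e\frac{vF}{r^2}
(\chi^{-\beta}+\xi^\alpha),\\
|\cN_2[\theta F]-\theta\cN_2[F]|&\le C\e|\theta|H\frac{F^2}r,\\
\big|\cN_3[\theta F]-\theta\cN_3[F]
-\theta^2F^3(\kappa v\theta_{vv}+m\theta_v)\big|
&\le C\e|\theta|H\frac{F^2}r .
\end{align*}
The first line uses that $V$ is independent of $r$. Also
$$\kappa v^2H_{vv}+mvH_v=mV-\beta(1-\kappa\beta)J\le mV-\beta J/2,$$
and $\chi(\chi^{-\beta}+\xi^\alpha)\le1+V^{\alpha/2}$. With (\ref{NF}) we
obtain
\begin{equation}\label{N1}
\mp\frac{|t|}{\e F}\cN[\psi^\pm]\ge
\frac{\theta^2S^2}\chi\Big(\frac\beta2J-mV\Big)-C|\theta|SH
-C(1+V^{\alpha/2}).
\end{equation}

If $m\xi^2\le\beta/4$, then $mV\le\beta J/4$ and $H\le3J$. Otherwise $\xi$
is bounded below. In that case the quantities
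$$S^2V/\chi\approx\xi^{2-2\mu}f(z)^2,\qquad
S\xi^\alpha\approx\xi^{\alpha-\mu}f(z),\qquad
SV\approx\xi^{\alpha-\mu}zf(z)$$
are bounded, by (\ref{f}) and $\alpha<1<\mu$. In both cases (\ref{N1}) and
Young's inequality give
\begin{equation}\label{N2}
\mp\frac{|t|}{\e F}\cN[\psi^\pm]\ge
J\Big(\frac\beta8\frac{\theta^2S^2}\chi-C\chi\Big)-C(1+V^{\alpha/2}).
\end{equation}

\medskip
2. Let $\Gamma=1-zf'(z)/f(z)\approx1$. Then
$$\pm\frac{|t|}{\e F}\psi^\pm_t=B\nu\theta\Gamma+|t|H_t-\nu H,$$
and
$$|t|\partial_tH_-=\beta\chi^{-\beta}+\frac\alpha\mu(\xi^\alpha+V)
\ge4\nu_0H_-,\qquad
|t|\partial_tV^{-\beta}=-\frac{\alpha\beta}\mu V^{-\beta}.$$
Add (\ref{N2}), and use $\chi^{1-\beta}\le1$ and
$CV^{\alpha/2}\le\nu_0V+C$. We get
$$\pm\frac{|t|}{\e F}\big(\psi^\pm_t-\cN[\psi^\pm]\big)
\ge B\nu\theta\Gamma+2\nu_0H_--C+X_\pm .$$
Here $X_-=0$. For the upper barrier $\theta\ge1$, and we may take
$$X_+=V^{-\beta}\Big(\frac\beta8\frac{(S\xi)^2}V-C\Big).$$
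If $\xi$ exceeds a large constant, then
$X_+\ge-C\xi^{-2\beta}\chi^{-\beta}\ge-\nu_0H_-$. If not, then $z\le C$, so
$S\xi\ge1/C$ by (\ref{P}), and $X_+\ge-C$. Therefore, for both signs,
$$\pm\frac{|t|}{\e F}\big(\psi^\pm_t-\cN[\psi^\pm]\big)
\ge B\nu\theta\Gamma+\nu_0H_--C .$$

Choose $B$ so that the right side is at least $1$ whenever $\theta\ge1/2$.
If $\theta<1/2$, the sign is $-$ and $H_-\ge1/(2\e_1)$. Then the right side
is at least $1$ for small $\e_1$.
\end{proof}

For $t_1<t_2<0$, we use the barriers on the sets
$$\cR_\pm=\{(x,t):\ t_1\le t\le t_2,\ v(x,t)>0,\ \e H_\pm\le\Lambda\},$$
where $H_\pm$ is evaluated at $(|x|,v(x,t),t)$. Since $r^{in}(t_2)>0$,
these are compact subsets of $\{v>0\}$. Put
$$\Omega(c,t_1)=\rho(t_1)+|t_1|+\omega(\rho(t_1),t_1).$$

\begin{proposition}\label{compare}
There are positive constants $\nu$, $B$, $N_2$ and $\e_0$ such that the
following holds whenever $\e_1\le\e_0$ and
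\begin{equation}\label{adm}
\Omega(c,t_1)\le\e_1^{N_2}.
\end{equation}
For the sign $-$, assume also that $r^{in}\ge\e_1\rho$ on $[t_1,t_2]$. Then
on $\cR_\pm$
\begin{equation}\label{crude}
-\frac F4\le v_r\le\frac{2^n}r\sup_{B_{2r}}v(\cdot,t)+\frac F4 .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] If $v_r>\psi^-$ on $\cR_-\cap\{t=t_1\}$, then $v_r>\psi^-$ on
$\cR_-$.
\item[(ii)] If $v_r<\psi^+$ on $\cR_+\cap\{t=t_1\}$, and $v\le8cr^\alpha$
in $\R^n\times[t_1,t_2]$, then $v_r<\psi^+$ on $\cR_+$.
\end{itemize}
\end{proposition}

\begin{proof}
1. On $\cR_\pm$ we have $(\e/\Lambda)^{1/\beta}\le\chi\le1$ and
$\xi^\alpha\le\Lambda/\e$. On $\cR_+$ we also have
$\xi^2\ge V\ge(\e/\Lambda)^{1/\beta}$, and on $\cR_-$ we have $\xi\ge\e$.
By (\ref{f}) and (\ref{P}), there is $N_1=N_1(n,m)$ such that, for small
$\e_1$,
$$\e^{N_1}\le\chi,\ \xi,\ S\le\e^{-N_1}\qquad\hbox{on }\cR_\pm .$$
With $N$ from Lemma~\ref{angular}, let
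$$N_2=N(N_1+2)+N_1(1+|p|),\qquad s=\frac{\min\{1,\,p+\mu q\}}\mu,\qquad
\nu=\min\Big\{\nu_0,\frac s{N_2}\Big\}.$$
Note that $s>0$ by (\ref{pq}). Take $B$ from Lemma~\ref{barrier}. On
$\cR_\pm$, (\ref{adm}) gives
$$r+|t|+\omega(r,t)\le\e^{-N_1(1+|p|)}(t/t_1)^s\,\Omega(c,t_1)
\le\e^{N(N_1+2)}.$$
So Lemma~\ref{angular} applies with $\delta=\e^{N_1+2}$. Since
$\delta r/|t|=\delta F/S\le\e^2F$, we get (\ref{crude}). Since
$r|\psi^\pm_v|\le CrF/v=CS/\chi$, we also get
\begin{equation}\label{force}
|e_r-\psi^\pm_ve|\le\delta\Big(\frac1S+\frac C\chi\Big)\frac F{|t|}
\le C\e^2\frac F{|t|}<\frac{\e F}{|t|}.
\end{equation}

\medskip
2. Consider a point of $\cR_\pm$ with $\e H_\pm=\Lambda$. In case (i),
$\psi^-\le-F<v_r$ there. In case (ii) we have $z\le8$, so
$F\ge f_0cr^{\alpha-1}$, and (\ref{crude}) gives
$$v_r\le2^{n+4}cr^{\alpha-1}+F/4<\Lambda F<\psi^+ .$$

Suppose that the conclusion fails. Take a point of $\cR_\pm$, with smallest
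time, at which $Z=v_r-\psi^\pm$ satisfies $\pm Z\ge0$. At this point
$t>t_1$ and $\e H_\pm<\Lambda$. Hence $Z=Z_r=0$ and
$\pm(Z_t-\kappa vZ_{rr})\ge0$ there. But (\ref{Z}), Lemma~\ref{barrier} and
(\ref{force}) give $\pm(Z_t-\kappa vZ_{rr})<0$.
\end{proof}

\section{Estimates on the inner radius and on the growth of $v$}\label{sec6}

We first apply the lower barrier, with $c$ so small that its initial
condition is vacuous.

\begin{lemma}\label{lower}
We have $r^{in}(t)\ge|t|^{1/\mu}/C$ for $t_0\le t<0$. Moreover, for some
choice of $c$, $t_1$ and $\e_1$, we have $v_r>\psi^-$ on $\cR_-$ for every
$t_2\in(t_1,0)$.
\end{lemma}

\begin{proof}
Let $\xi_0\in(0,1/2)$ be a small constant, fixed below. Let $\e_1\le\xi_0$
be small, and take $A\ge1$ with $\e_1A^\alpha>\Lambda$. We can choose $c$
and $t_1$ so that (\ref{adm}) holds and
$$r^{in}(t_1)\ge A\rho(t_1).$$
Indeed, if $p>0$, take first $|t_1|$ and then $c$ small. If $p\le0$, define
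$c$ by $A\rho(t_1)=r^{in}(t_1)$. Then $dp+q>0$ by (\ref{pq}), and
Lemma~\ref{rough} shows that $\Omega(c,t_1)\to0$ as $t_1\to0$.

The set $\cR_-\cap\{t=t_1\}$ is now empty. By Proposition~\ref{compare}(i),
it suffices to prove that $r^{in}>\xi_0\rho$ on $[t_1,0)$.

Suppose that $t_2$ is the first time at which
$a:=r^{in}(t_2)=\xi_0\rho(t_2)$. Then $v_r>\psi^-$ on $\cR_-$. Let
$s=\max\{t_1,2^\mu t_2\}$. We have $r^{in}(s)\ge2a$ and $t_2-s\le3|t_2|$.
Choose $y$ with $|y|\le3a/2$ and $v(y,t_2)>0$. By Lemma~\ref{speed} in
$B_{a/2}(y)$, there is a point $(x,t)\in B_{2a}\times[s,t_2]$ with
$v(x,t)\ge\delta_0a^2/(12|t_2|)$. At this point
$$\chi\ge\delta_0/48,\qquad\xi\le2\xi_0,\qquad z\le2 .$$
So $\e H_-\le1/2$ if $\e_1$ is small, and therefore $v_r>F/2$. On the other
hand, (\ref{crude}) and (\ref{quad}) give $v_r\le2^{n+2}r/|t|+F/4$. Hence
$S\le2^{n+4}$. But $S\ge\frac12(2\xi_0)^{-\mu}f_0$ by (\ref{P}). This is a
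contradiction if $\xi_0$ is small.
\end{proof}

\begin{lemma}\label{upper}
We have $v\le Cr^\alpha$ in $\R^n\times[t_0,0]$.
\end{lemma}

\begin{proof}
1. Fix $A\ge1$ large and then $\e_1$ small, as required below. Let $M(R)$
be the supremum of $v$ on $B_R\times[t_0,0]$. It is bounded and continuous,
and $M(R)\to0$ as $R\to0$. Suppose that the lemma is false. Then there are
arbitrarily small $R$ such that $\bar c=M(R)/R^\alpha\ge1$ and
$$M(R')\le\bar c\,R'^\alpha\quad\hbox{for all }R'\ge R .$$
For such $R$ put $t_1=-R^\mu/\bar c$ and $c=\Lambda\bar c$. Then
$\rho(t_1)=\Lambda^{1/\mu}R$. Also $R^2/|t_1|=M(R)$, so
$R^2\le|t_1|\le R^\mu$. Writing $|t_1|=R^s$ with $\mu\le s\le2$, we see
from (\ref{pq}) that $p+sq\ge(2-s)(p+\mu q)/\alpha$. Thus
$$\omega(R,t_1)\le M(R)^{(p+\mu q)/\alpha}.$$
We can therefore fix $R$ so that (\ref{adm}) holds and $2t_1\ge t_0$.

For $t_0\le t\le t_1$ we have $v\le\bar cr^\alpha$. This follows from the
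choice of $R$ if $r\ge R$, and from (\ref{quad}) if $r\le R$. Since
$v/r^\alpha$ is unbounded, there is a first time $t_2\in(t_1,0)$ such that
$$v(x_2,t_2)=8c|x_2|^\alpha\quad\hbox{for some }x_2\neq0 .$$
Necessarily $|x_2|<R$. On $\cR_+\cap\{t=t_1\}$, (\ref{crude}) gives
$v_r\le2^{n+1}\bar cr^{\alpha-1}+F/4<F$. By Proposition~\ref{compare}(ii),
$v_r<\psi^+$ on $\cR_+$.

\medskip
2. We claim that
\begin{equation}\label{four}
v<4cr^\alpha\qquad\hbox{for }0<r\le A\rho(t),\quad t_1\le t\le t_2 .
\end{equation}
If not, move outward along a ray at a fixed time, up to the first point
with $r>0$ and $v=4cr^\alpha$. There $rv_r\ge\alpha v$ and
$\chi\xi^\mu=4$. So $1\le\xi\le A$, $H_+\le C(A)$ and $z\ge2$. For small
$\e_1$ the point lies in $\cR_+$. Since $f(z)/z$ is strictly decreasing,
$$\alpha\le\frac{r\psi^+}v=(1+\e H_+)\frac{f(z)}z
\le\big(1+\e_1C(A)\big)\frac{f(2)}2 .$$
As $f(2)/2<f(1)=\alpha$, this is impossible for small $\e_1$.

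\medskip
3. Let $r_2=|x_2|$. By (\ref{four}), $A\rho(t_2)<r_2<\rho(t_1)$. So
$r_2=A\rho(t')$ for some $t'\in(t_1,t_2)$, and
$v(x_2,t')<4cr_2^\alpha$. The function
$$\tilde v(y,s)=\frac{v(r_2y,\ t_2+sr_2^\mu/c)}{c\,r_2^\alpha}$$
is a solution, and it is bounded by $16$ in $B_2\times[-1,0]$. At the point
$y=x_2/r_2$ it increases by more than $4$ during a final time interval of
length $c(t_2-t')/r_2^\mu\le A^{-\mu}$. This contradicts
Lemma~\ref{holder} if $A$ is large.
\end{proof}

\section{Asymptotic behavior of $v$; Regularity of the free boundary}
\label{sec7}

Let $v_\lambda(x,t)=\lambda^{-\alpha}v(\lambda x,\lambda^\mu t)$. By Lemmas
\ref{upper} and \ref{holder}, this family is precompact for locally uniform
convergence in $\R^n\times(-\infty,0]$ as $\lambda\to0$. Let $\cW$ be the
set of its limits. It is invariant under the same rescaling. The
convergence to $W\in\cW$ is smooth on compact subsets of $\{W>0,\ t<0\}$.

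\begin{proposition}[(i) of Theorem~\ref{main}]\label{conv}
There is $c_*\in(0,\infty)$ such that $v_\lambda\to g_{c_*}$ locally
uniformly in $\R^n\times\R$.
\end{proposition}

\begin{proof}
1. Each $W\in\cW$ is radial, by (\ref{oscv}) and $p+\mu q>0$. By
(\ref{AB}) it is subharmonic in $x$, hence nondecreasing in $r$, and it is
nondecreasing in $t$. By Lemma~\ref{lower} it vanishes for
$r\le|t|^{1/\mu}/C$.

For small $\varrho$, $v$ vanishes in $B_\varrho$ at time $-C\varrho^\mu$,
while $r^{in}(0)=0$. So Lemma~\ref{speed} shows that $v$ exceeds
$\varrho^\alpha/C$ somewhere in $B_\varrho\times[-C\varrho^\mu,0]$. Hence
\begin{equation}\label{nondeg}
W(x,0)\ge r^\alpha/C\qquad\hbox{for all }W\in\cW .
\end{equation}
By equicontinuity and the scale invariance of $\cW$, $W>0$ for
$r\ge C|t|^{1/\mu}$. So for $t<0$, the positive set of $W(\cdot,t)$ is the
exterior of a ball of positive radius.

\medskip
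2. The quantities $\xi$, $\chi$ and $v_r/F_c(r,v)$ are invariant under the
rescaling, and $\e(t)\to0$ as $t\to0$. Hence we have the following
implication.
\begin{itemize}
\item[$(*)$] If $v_r>\psi^-$ on $\cR_-$ for every $t_2<0$, then every
$W\in\cW$ satisfies $W_r\ge F_{c'}(r,W)$ on $\{W>0,\ t<0\}$, where
$c'=ce^{-B\e_1}$.
\end{itemize}
Let $c_*$ be the supremum of all $c'>0$ for which the inequality in $(*)$
holds for every $W\in\cW$. By Lemma~\ref{lower}, $c_*>0$. Since
$F_c(r,v)\to\infty$ as $c\to\infty$, $c_*<\infty$.

Fix $W\in\cW$ and let $Z=W_r-F_{c_*}(r,W)\ge0$. By (\ref{Z}) and
(\ref{NF}), $Z$ solves a homogeneous linear parabolic equation on
$\{W>0,\ t<0\}$. By the strong maximum principle, $Z(\cdot,-1)$ is either
identically zero or everywhere positive on $\{W(\cdot,-1)>0\}$.

\medskip
3. Suppose it is positive. For small $\e_1$ let $c=c_*e^{2B\e_1}$. We claim
that
\begin{equation}\label{strict}
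W_r>(1-\e_1H_-)F_c(r,W)\qquad\hbox{on }\{W(\cdot,-1)>0\},
\end{equation}
where $H_-$ is evaluated on $W$ at $t=-1$. By (\ref{F}),
$F_c\le(1+C_1\e_1)F_{c_*}$ with $C_1$ independent of $\e_1$. So
(\ref{strict}) holds wherever $H_-\ge C_1$. The points with $H_-\le C_1$
lie in a compact subset of $\{W(\cdot,-1)>0\}$ which does not depend on
$\e_1$, and $Z$ has a positive minimum on this set. Hence (\ref{strict})
holds for small $\e_1$. Fix such an $\e_1$. By Lemma~\ref{lower} we may
assume also that $r^{in}\ge\e_1\rho$ on $[t_0,0)$.

Let $v_{\lambda_i}\to W$ and put $t_1=-\lambda_i^\mu$. For large $i$,
(\ref{adm}) holds, because $p+\mu q>0$. After rescaling, the sets
$\cR_-\cap\{t=t_1\}$ lie in a fixed annulus, and $v_{\lambda_i}(\cdot,-1)$
has a fixed positive lower bound on them. So for large $i$ they lie in one
compact subset of $\{W(\cdot,-1)>0\}$. By (\ref{strict}) and $C^1$
convergence, $v_r>\psi^-$ on $\cR_-\cap\{t=t_1\}$.

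Proposition~\ref{compare}(i) now shows that $(*)$ applies with
$c'=c_*e^{B\e_1}>c_*$. This contradicts the definition of $c_*$.

\medskip
4. Thus $Z(\cdot,-1)=0$ for every $W\in\cW$. By scale invariance, $Z=0$ for
all $t<0$. On $\{W>0,\ t<0\}$ define the smooth function $\tau$ by
$W(r,t)=g_{c_*}(r,\tau(r,t))$, using Lemma~\ref{lemf}. Then $Z=0$ gives
$\tau_r=0$, and (\ref{pressure}) gives $\tau_t=1$. So
$W(x,t)=g_{c_*}(x,t+s_0)$ for a constant $s_0$. Since $W$ has a hole at all
negative times, $s_0\le0$. By (\ref{nondeg}), $s_0=0$. This proves the
convergence for $t\le0$.

For $t\ge0$, Lemma~\ref{upper} and the comparison principle give
$v_\lambda\le g_C$. So the family is precompact in all of $\R^n\times\R$.
Every limit is a nonnegative continuous solution which equals
$c_*r^\alpha$ at $t=0$. By uniqueness (\cite{BCP}, \cite{DK}) it is
$g_{c_*}$.
\end{proof}

\begin{corollary}[(ii) and (iii) of Theorem~\ref{main}]
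Statements (ii) and (iii) hold with $c=c_*$ and
$\gamma=\gamma_0(p+\mu q)/\mu$.
\end{corollary}

\begin{proof}
Let $R_*=\xi_*c_*^{1/\mu}$ and $0<\eta<1$. Proposition~\ref{conv}, applied
with $\lambda=|x|$, shows that
\begin{equation}\label{out}
v(x,t)>0\quad\hbox{if }t<0,\ \ |x|\ge(1+\eta)R_*|t|^{1/\mu}
\hbox{ and }|x|\hbox{ is small}.
\end{equation}
Fix $r_1$ so that (\ref{out}) holds in $B_{r_1}$ for $\eta=1/2$.

By Lemma~\ref{lower} there is $A>1$ such that $v_\lambda(\cdot,-A)=0$ in
$B_{R_*}$ for all small $\lambda$. Also $v_\lambda\to0$ uniformly on
$B_{R_*}\times[-A,-1]$. By Lemma~\ref{speed},
\begin{equation}\label{in}
r^{in}(t)\ge(1-\eta)R_*|t|^{1/\mu}\quad\hbox{for }t<0\hbox{ close to }0 .
\end{equation}

Let $|x_0|=R_*$ and let $\delta\le\bar\delta$ be small. Since $g_{c_*}$ is
smooth up to its free boundary with positive slope, a rotation and a fixed
rescaling around $(x_0,-1)$ make it satisfy the hypothesis of
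Lemma~\ref{kkv} with $\delta/2$. By uniform convergence and (\ref{in}), the
same rescaling of $v_\lambda$ satisfies it with $\delta$ for small
$\lambda$, uniformly in $x_0$.

Hence, in a fixed shell around $\partial B_{R_*}$, all derivatives of
$v_\lambda(\cdot,-1)$ are uniformly bounded on the positive set, and
$\partial_rv_\lambda\ge1/C$ there. So the free boundary in this shell is a
radial graph which is bounded in every $C^j$ norm. By (\ref{out}) and
(\ref{in}), it is the whole free boundary in $B_{r_1/\lambda}$, and it
converges uniformly to $\partial B_{R_*}$. The convergence is therefore
smooth, which proves (ii).

Let $R^{in}$ and $R^{out}$ be the smallest and largest radii of this graph.
On the sphere of radius $R^{out}$, the function $v_\lambda(\cdot,-1)$
vanishes at one point and is at least $(R^{out}-R^{in})/C$ at another. By
(\ref{oscv}),
$$R^{out}-R^{in}\le C\lambda^{\gamma_0(p+\mu q)}.$$
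With $\lambda=|t|^{1/\mu}$ this is (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
An irreducible group fixes no nonzero vector. It also fixes no nonzero
traceless quadratic form, since the eigenspaces of such a form would be
invariant. So (a) holds with $\ell=3$ for $m>3$. If $n=2$, an irreducible
closed group contains the rotation by $2\pi/k$ for some $k\ge3$, so (b)
holds for $m>2$.

Conversely, let $E$ be an invariant subspace with $0<\dim E<n$. Let $u_0$
be the characteristic function of $\{{\rm dist}(x,E)>1\}$. It is
$G$-invariant, and the solution is invariant under translations along $E$.
So its rescalings cannot converge to any $g_c$.
\end{proof}

\end{document}
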